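\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\UB}{\mathbb{B}}
\newcommand{\RE}{\mathrm{Re}\,}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\grad}{\mathrm{grad}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Cdim}{\mathrm{Confdim}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The unit ball and the conformal dimension]{A characterization of the unit ball via the conformal dimension at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

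\begin{abstract}
We study compact aspherical K\"ahler manifolds of dimension $n\geq2$ with word hyperbolic fundamental group. We prove that the boundary at infinity has conformal dimension at least $2n$, with equality exactly for quotients of the unit ball. There is no curvature hypothesis, and the conformal dimension is not assumed to be attained. We first obtain a sharp integrability theorem for the Bergman kernel. In the borderline case, potential scaling gives a potential whose differential has constant length, and from it we construct a proper holomorphic map to the ball.
\end{abstract}

\maketitle

\section{Introduction}

A central question in several complex variables is how to recognize the unit ball $\UB^n$, and the other bounded symmetric domains, among complex manifolds with a compact quotient. The classical answers use the boundary. By Wong~\cite{Wong} and Rosay~\cite{Rosay}, \textit{a bounded domain with $C^2$ boundary which covers a compact manifold is biholomorphic to the ball}. By Frankel~\cite{Frankel}, \textit{it is symmetric if convexity is assumed in place of smoothness}. To treat manifolds without boundary, Lee~\cite{Lee} and Choi-Lee~\cite{CL} developed the method of potential scaling. They showed that \textit{a K\"ahler-Einstein potential whose differential has the same constant length as on the ball produces a complete holomorphic vector field}. Choi-Lee-Seo~\cite{CLS} deduced that \textit{the universal covering of a compact manifold carries such a potential only if it is the ball}. In these works a suitable potential is assumed to exist, or comes from a strongly pseudoconvex boundary point.

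When the fundamental group $\Gamma$ is word hyperbolic, the universal covering does have a boundary, the Gromov boundary $\partial\Gamma$. Its (Ahlfors regular) \emph{conformal dimension} $\Cdim(\partial\Gamma)$ is the infimum of the numbers $Q$ for which $\partial\Gamma$ has an Ahlfors $Q$-regular metric quasisymmetric to a visual metric. It is a quasi-isometry invariant, and equals $2n$ for a compact quotient of $\UB^n$ (Pansu~\cite{Pansu}). Bonk-Kleiner~\cite{BK} proved that \textit{if it is attained and equals the topological dimension $k\geq2$ of $\partial\Gamma$, then $\Gamma$ acts properly and cocompactly on real hyperbolic $(k+1)$-space}. In the complex case, the rigidity theorems of Siu~\cite{Siu}, Hamenst\"adt~\cite{Ham} and Bourdon~\cite{Bou96} start from a group already known to be a lattice.

\medskip

Our main result recognizes the ball from this one number.

\begin{theorem}\label{thm:main}
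Let $X$ be a compact aspherical K\"ahler manifold of dimension $n\geq2$ whose fundamental group $\Gamma$ is word hyperbolic. Then
\[
\Cdim(\partial\Gamma)\geq 2n\;,
\]
and equality holds if and only if the universal covering of $X$ is biholomorphic to $\UB^n$.
\end{theorem}

The theorem applies to every contractible bounded domain with a compact manifold quotient which is Gromov hyperbolic for its K\"ahler-Einstein metric, whatever its Euclidean boundary is. It also applies to every compact K\"ahler manifold of negative sectional curvature. For instance, the inequality is strict for the examples of Mostow-Siu~\cite{MS} and Stover-Toledo~\cite{ST}.

\medskip

The proof goes through the Bergman kernel. Let $M$ be the universal covering of a compact K\"ahler manifold $X$, let $\omega_0$ be the lifted K\"ahler form, and put $dV=\omega_0^n$. Following Gromov~\cite{Gromov}, $X$ is \emph{K\"ahler hyperbolic} if $\omega_0=d\vartheta$ for a bounded $1$-form $\vartheta$. The length of an $(n,0)$-form $F$ is given by $i^{n^2}F\wedge\overline F=\abs{F}^2dV$. The \emph{Bergman form} at $o\in M$ is the Bergman kernel with its second variable fixed at $o$. In other words, it is the $L^2$ holomorphic $n$-form $F$ such that
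\begin{equation}\label{eqn:reproducing}
\int_M i^{n^2}k\wedge\overline F=k(o)
\end{equation}
for all $L^2$ holomorphic $n$-forms $k$, where $k(o)$ is read in a fixed unit frame. On the ball, $F\in L^p(dV)$ exactly when $p>2n/(n+1)$.

\begin{theorem}\label{thm:Bergman}
Let $X$ be a compact K\"ahler hyperbolic manifold of dimension $n\geq2$ with fundamental group $\Gamma$, and let $F$ be the Bergman form of $M$ at a point $o$.
\begin{enumerate}
\item $F\in L^p(dV)$ for every $p>2n/(n+1)$.
\item Suppose that $\Gamma$ is word hyperbolic and that $F\notin L^p(dV)$ for every $p<2n/(n+1)$. Then there is a proper holomorphic map $\Phi:M\to\UB^n$ which is equivariant for a homomorphism $\Gamma\to\Aut(\UB^n)$.
\end{enumerate}
\end{theorem}

In Section~\ref{sec:construction} we construct potentials of prescribed size. In Section~\ref{sec:Bergman} we solve a K\"ahler-Einstein equation with the Bergman form on its right-hand side, and obtain (1) from an $L^2$ estimate. Under the hypothesis of (2) this estimate is nearly an equality. Potential scaling then yields the holomorphic vector field of \cite{CL}, for a metric which may degenerate along a divisor (Section~\ref{sec:convergence}). We construct $\Phi$ in Section~\ref{sec:existence}, and prove Theorem~\ref{thm:main} in the last section.

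\section{Construction of K\"ahler potentials}\label{sec:construction}

In this section, we will construct strictly plurisubharmonic functions $\psi$ on $M$ such that $e^{-\psi}$ dominates given data with comparable norm.

\medskip

Until the end of Section~\ref{sec:existence}, $X$ is as in Theorem~\ref{thm:Bergman}. By \cite{Gromov}, $X$ is projective and $M$ carries a nonzero $L^2$ holomorphic $n$-form. We write $d^c=\frac i2(\bar\partial-\partial)$, so that $dd^c=i\partial\bar\partial$. Lengths and distances refer to $\omega_0$ unless stated otherwise. The letters $c,C$ denote positive constants depending only on $X,\omega_0,\vartheta,o$.

Let $T$ be a product of $n-1$ smooth closed semipositive $(1,1)$-forms, and let $f$ be a real $C^1$ function vanishing on the boundary of a smoothly bounded domain. On this domain $\int f^2\omega_0\wedge T=-2\int f\,df\wedge\vartheta\wedge T$, so the Cauchy-Schwarz inequality gives
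\begin{equation}\label{eqn:Poincare}
\int f^2\,\omega_0\wedge T\leq C\int df\wedge d^cf\wedge T\;.
\end{equation}
This is Gromov's argument in \cite{Gromov}. By cutting off, \eqref{eqn:Poincare} also holds on $M$ when $T$ is bounded and $f,df\in L^2$.

Fix $m=n+2$, and let $a=(a_\gamma)$ be a nonzero, nonnegative element of $\ell^m(\Gamma)$.

\begin{lemma}\label{lem:majorant}
There is a plurisuperharmonic function $y>0$ on $M$ such that
\[
-dd^cy\geq cy\,\omega_0\;,\qquad \int_My^m\,dV\leq C\sum_\gamma a_\gamma^m\;,
\]
and $y\geq ca_\gamma$ on the ball of radius $c$ about $\gamma o$ for each $\gamma$.
\end{lemma}

\begin{proof}
Take an ample hypersurface of $X$ missing the image of $o$, and let $M'$ be the complement of its preimage. It covers an affine variety, so it is Stein. Fix a coordinate ball $B\Subset M'$ about $o$ with disjoint translates, and $\chi\in C_c^\infty(B)$ with $0\leq\chi\leq1$ and $\chi=1$ near $o$.

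Suppose first that $a$ has finite support, and put $g=\sum a_\gamma\,\chi\circ\gamma^{-1}$. Let $D\Subset M'$ be a domain with a smooth strictly plurisubharmonic defining function $\lambda$, containing $\gamma\overline B$ whenever $a_\gamma\neq0$. Let $c_0>0$ be a small constant to be chosen, and let $0<\tau\leq1$. Starting from $y_0=0$, we solve
\[
\bigl(-dd^cy_{k+1}-(g+c_0y_k)\omega_0\bigr)^n=\tau^n\omega_0^n\;,\qquad y_{k+1}|_{\partial D}=0\;,
\]
with the form in parentheses positive. By Guan-Li~\cite[Theorem 1.1]{GL}, such a nondegenerate Dirichlet problem, with an arbitrary smooth background form, has a solution in $C^\infty(\overline D)$ once it has a smooth subsolution. A large multiple of $\lambda$ is a subsolution for $-y_{k+1}$. The comparison principle gives inductively $0\leq y_k\leq y_{k+1}\leq-C_k\lambda$, where $C_k$ depends on $D,a,k$ but not on $\tau$.

Write $y=y_{k+1}$, $\alpha=-dd^cy$ and $A_l=\int_Dy^{m-l}\alpha^l\wedge\omega_0^{n-l}$. Applying \eqref{eqn:Poincare} to $f=y^{(m-l)/2}$ and integrating by parts, we get
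\[
A_l\leq CA_{l+1}\qquad(0\leq l<n)\;.
\]
The smallest eigenvalue of $\alpha$ is at most $g+c_0y+\tau$. Hence $\alpha^n\leq n(g+c_0y+\tau)\alpha^{n-1}\wedge\omega_0$, and
\[
A_n\leq2nc_0A_{n-1}+n\int_{\{c_0y<g\}}gy^2\alpha^{n-1}\wedge\omega_0+n\tau\int_Dy^2\alpha^{n-1}\wedge\omega_0\;.
\]
Choose $c_0$ so that the first term is at most $A_n/2$. On $\gamma B\cap\{c_0y<g\}$ we have $y<a_\gamma/c_0$ and $\alpha=dd^c\max(-y,-a_\gamma/c_0)$. So the Chern-Levine-Nirenberg inequality bounds the second term by $C\sum a_\gamma^m$. The last term tends to $0$ with $\tau$ for fixed $k$, because $y\leq-C_k\lambda$ and Stokes' theorem give
\[
\int_D\alpha^{n-1}\wedge\omega_0\leq\int_D(C_kdd^c\lambda)^{n-1}\wedge\omega_0\;.
\]
Therefore $\limsup_{\tau\to0}\int_Dy_{k+1}^m\,dV\leq C\sum a_\gamma^m$.

Let $\tau\to0$ along a sequence for which every $y_k$ converges in $L^1_{loc}$, and then take the increasing limit as $k\to\infty$. We obtain $y\geq0$ on $D$ with the required integral bound and
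\begin{equation}\label{eqn:super}
-dd^cy\geq(g+c_0y)\omega_0\;.
\end{equation}
Now let $D$ exhaust $M'$ and let finite truncations increase to a general $a$. Compactness in $L^1_{loc}$ gives such a function on $M'$. Since $-y\leq0$, it extends plurisubharmonically to $M$, and \eqref{eqn:super} persists. Finally $y\geq0$ and $-\Delta y\geq ca_\gamma$ on a fixed ball about $\gamma o$, so $y\geq ca_\gamma$ on a smaller ball. The minimum principle gives $y>0$.
\end{proof}

We regularize $-\log y$ by gluing, as in B\l ocki-Ko\l odziej~\cite{BlK}.

\begin{proposition}\label{prop:barrier}
There is a smooth function $\psi$ on $M$ such that $dd^c\psi\geq c\omega_0$,
\[
e^{-\psi(\gamma o)}\geq ca_\gamma\;,\qquad\int_Me^{-m\psi}dV\leq C\sum_\gamma a_\gamma^m\;,
\]
and, for each $k\geq1$, $\abs{\nabla^k\psi}$ is bounded independently of $a$.
\end{proposition}

\begin{proof}
The function $\psi_0=-\log y$ satisfies $dd^c\psi_0\geq c\omega_0$. Cover $M$ by the lifts of finitely many charts of $X$, and in each chart put $\psi_r(z)=\sup_{\abs{z'-z}\leq r}\psi_0(z')$. Then $e^{-\psi_r(z)}$ is the infimum of $y$ on a ball, so it is a positive, increasing, concave function of $-\log r$. Consequently, for fixed $K>1$ and small $r$,
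\[
0\leq\psi_{Kr}-\psi_r\leq C_K/\abs{\log r}\;.
\]
Thus the oscillation of $\psi_r$ on balls of radius $r$ tends to $0$ with $r$, uniformly in $a$ and in the position. So does the difference of the functions $\psi_r$ of two overlapping charts. Mollify each $\psi_r$ at scale $r$. The resulting functions $\tilde\psi_i$ satisfy $dd^c\tilde\psi_i\geq(c/2)\omega_0$, and their derivatives are bounded in terms of $r$.

Take smooth functions $\chi_i\leq0$, lifted from $X$, equal to $-1$ near the boundary of the $i$-th chart and to $0$ on smaller sets which still cover $M$. Fix $\varepsilon>0$ with $\varepsilon dd^c\chi_i\geq-(c/4)\omega_0$, and then $r$ so small that the $\tilde\psi_i$ differ by less than $\varepsilon/4$. A regularized maximum $\psi$ of the functions $\tilde\psi_i+\varepsilon\chi_i$ is smooth, with the required bounds on $dd^c\psi$ and $\nabla^k\psi$. Up to additive constants it lies between $\psi_0$ and the supremum of $\psi_0$ on a ball of radius $Cr$. Lemma~\ref{lem:majorant} gives the other two estimates.
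\end{proof}

Since $\psi$ is Lipschitz and $e^{-m\psi}$ is integrable, $\psi$ is an exhaustion function. In particular $M$ is Stein. We fix one such function, add a constant to make it nonnegative, and denote it by $\varphi_0$.

\section{Integrability of the Bergman kernel}\label{sec:Bergman}

In this section, we will prove Theorem~\ref{thm:Bergman}~(1), keeping track of the defect in the estimate. Put
\[
t_0=\inf\Bigl\{t>0:\int_M\abs{F}^{2t}dV<\infty\Bigr\}\leq1\;.
\]
Since $\abs{F}$ is bounded, the integral is finite for all $t>t_0$. We assume from now on that $t_0\geq n/(n+1)$, and will show that equality holds. In particular $F\neq0$, so $F(o)\neq0$. By H\"older's inequality and $e^{-m\varphi_0}\in L^1$,
\begin{equation}\label{eqn:Holder}
\int_M\bigl(\abs{F}^2e^{\varepsilon\varphi_0}\bigr)^tdV<\infty\quad\text{implies}\quad\frac1{t_0}\geq\frac1t+\frac\varepsilon m\;.
\end{equation}
For $0<\varepsilon\leq1$ and large $R$, the function $h=\varepsilon R(1-e^{-\varphi_0/R})\geq0$ is bounded and strictly plurisubharmonic. It increases to $\varepsilon\varphi_0$ as $R\to\infty$, and
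\begin{equation}\label{eqn:h}
dh\wedge d^ch\leq C\varepsilon\,dd^ch\;,\qquad\abs{\nabla^kh}\leq C_k\varepsilon\quad(k\geq1)\;.
\end{equation}

As in Berndtsson-Charpentier~\cite{BC}, we apply H\"ormander's estimate to $Fe^\Psi$ with the weight $e^{-\Psi}$. Let $\Pi$ be the orthogonal projection onto the holomorphic $n$-forms in $L^2(e^{-\Psi})$.

\begin{lemma}\label{lem:projection}
Let $\Psi$ be smooth with $\int\abs{F}^2e^\Psi dV<\infty$. Suppose that $\Psi$ is either bounded, or a Lipschitz exhaustion function with $dd^c\Psi$ bounded below by a positive multiple of $\omega_0$. Then the norm of $\Pi(Fe^\Psi)$ is bounded in terms of the supremum of $\Psi$ on a fixed neighborhood of $o$.
\end{lemma}

\begin{proof}
The inner product of a holomorphic $k\in L^2(e^{-\Psi})$ with $Fe^\Psi$ is the left-hand side of \eqref{eqn:reproducing}. By the mean value inequality, it suffices to show that this equals $k(o)$. This is clear if $\Psi$ is bounded. Otherwise we approximate $k$ by holomorphic forms in the unweighted space.

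Take a smooth, bounded, concave function $\lambda$ with $\lambda'>0$, $\abs{\lambda''}\leq C\lambda'$ and $\lambda(s)=s$ for $s\leq2$. For large $R$, the function $\Psi_R=R\lambda(\Psi/R)\leq\Psi$ is bounded and strictly plurisubharmonic. Let $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. H\"ormander's estimate solves $\bar\partial k_R=\bar\partial(\chi(\Psi/R)k)$ with $\int\abs{k_R}^2e^{-\Psi_R}dV=O(R^{-2})$. Then $\chi(\Psi/R)k-k_R$ is an $L^2$ holomorphic form converging to $k$ in $L^2(e^{-\Psi})$.
\end{proof}

With $\Psi=h$, H\"ormander's estimate and \eqref{eqn:h} give $\int\abs{F}^2e^h\leq C+C\varepsilon\int\abs{F}^2e^h$. Taking $\varepsilon$ small and $R\to\infty$, we see from \eqref{eqn:Holder} that $t_0<1$.

\medskip

Let $\varepsilon_j=1/j$. Choose $t_j\in(t_0,1)$ with $t_j\to t_0$ and $1/t_j+\varepsilon_j/m>1/t_0$, and put $b_j=1-t_j$. By \eqref{eqn:Holder} we can choose $R_j$ so that the corresponding $h_j$ satisfies
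\[
S_j:=\int_MG_j^{t_j}dV\longrightarrow\infty\;,\qquad\text{where }G_j=\abs{F}^2e^{h_j}\;.
\]
We drop the index $j$ for the rest of this section. The constants $c,C$ do not depend on it.

Take a compact set $K$ with $\Gamma K=M$ and put $a_\gamma=(\max_{\gamma K}G)^{t/m}$. The mean value inequality gives $\sum a_\gamma^m\leq CS$. With $\psi$ from Proposition~\ref{prop:barrier}, the function $\rho=(m/t)\psi-C$ has uniformly bounded derivatives and satisfies
\begin{equation}\label{eqn:rho}
dd^c\rho\geq c\omega_0\;,\qquad G\leq e^{-\rho}\;,\qquad S\leq\int_Me^{-t\rho}dV\leq CS\;.
\end{equation}
We consider the equation
\begin{equation}\label{eqn:KE}
\omega^n=e^\varphi(G+\varepsilon e^{-\rho})\,\omega_0^n\;,\qquad\omega=dd^c\varphi>0\;.
\end{equation}
The metric $dd^c\rho$ is complete with bounded geometry, and $\log(Ge^\rho+\varepsilon)$ is bounded with all its derivatives by the Cauchy estimates. So the theorem of Cheng-Yau~\cite{CY} provides a solution $\varphi=\rho+v$ such that $v$ is bounded with all its derivatives and $\omega$ is equivalent to $\omega_0$. These bounds depend on $j$, but the following ones do not.

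\begin{lemma}\label{lem:pointwise}
We have $v\geq-C$, $\omega^n\leq C\omega_0^n$ and $\omega\leq Ce^{Cv}\omega_0$. In particular $\varphi\leq C-\log G$.
\end{lemma}

\begin{proof}
We use the Omori-Yau maximum principle. At almost minimum points of $v$, we get $(dd^c\rho)^n\leq(2e^v+o(1))\omega_0^n$, which is the first estimate.

Put $f=\log(\omega^n/\omega_0^n)$. The complex Hessians of $\log G$ and of $-\rho$ are at least $-C\omega_0$, hence so is that of $\log(G+\varepsilon e^{-\rho})$. Thus $dd^cf\geq\omega-C\omega_0$. At almost maximum points of $f$ we get $\omega\leq C\omega_0$, so $f\leq C$.

It also follows that $\Ric_\omega\leq C\omega_0$, so the Aubin-Yau inequality~\cite{Yau} gives $\Delta_\omega\log\tr_{\omega_0}\omega\geq-C\,\tr_\omega\omega_0$. Moreover $\Delta_\omega v\leq n-c\,\tr_\omega\omega_0$. For a large constant $A$, at almost maximum points of $\log\tr_{\omega_0}\omega-Av$ we therefore have $\tr_\omega\omega_0\leq C$. At these points $\tr_{\omega_0}\omega\leq Ce^f(\tr_\omega\omega_0)^{n-1}\leq C$. Together with $v\geq-C$, this is the third estimate.
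\end{proof}

Put $N=\norm{\partial\varphi}_\omega^2$, so that $N\omega^n=n\,d\varphi\wedge d^c\varphi\wedge\omega^{n-1}$, and let
\[
I=\int_MGe^{b\varphi}dV\;,\qquad J=\int_Me^{-t\varphi}\omega^n\;.
\]

\begin{lemma}\label{lem:integrals}
We have $cS\leq I\leq J\leq CS$ and $J-I=o(S)$. Moreover
\[
\int_MNe^{-t\varphi}\omega^n=\frac nt\,J\;,\qquad\int_Me^{-t\varphi}\omega_0\wedge\omega^{n-1}\leq CS\;.
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:pointwise} and \eqref{eqn:rho} give $J\leq C\int e^{-t\varphi}dV\leq CS$. Since $G^t=(Ge^{b\varphi})^t(e^{-t\varphi})^b$, H\"older's inequality gives $S\leq I^t(CS)^b$, so $I\geq cS$. By \eqref{eqn:KE} and $\varepsilon e^v\leq\omega^n/\omega_0^n\leq C$,
\[
0\leq J-I=\int_M\varepsilon e^{bv}e^{-t\rho}dV\leq C\varepsilon^tS\;.
\]
The identity is Stokes' theorem for $e^{-t\varphi}d^c\varphi\wedge\omega^{n-1}$, which is integrable together with its differential. The last estimate is \eqref{eqn:Poincare} for $f=e^{-t\varphi/2}$ and $T=\omega^{n-1}$.
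\end{proof}

Now let $\Psi=b\varphi+h$ and $\Theta=dd^c\Psi$. Denote by $\grad_\Theta$ the $(1,0)$-part of the gradient with respect to $\Theta$, and consider the section $\xi^0=Fe^\Psi\otimes\grad_\Theta\Psi$ of $K_M\otimes T^{1,0}M$.

\begin{proposition}\label{prop:defect}
We have $t_0=n/(n+1)$. Moreover there are sections $\xi$ of $K_M\otimes T^{1,0}M$ such that
\begin{equation}\label{eqn:defect}
E:=\int_M\bigl(\abs{\xi-\xi^0}_\Theta^2+\abs{\bar\partial\xi}^2\bigr)e^{-\Psi}dV=o(S)\;.
\end{equation}
Here $\abs{\,\cdot\,}_\Theta$ measures the tangent factor by $\Theta$.
\end{proposition}

\begin{proof}
We work in $L^2(e^{-\Psi})$ with the metric $\omega_0$. Put $g=Fe^\Psi$ and $g_1=g-\Pi g$. Lemma~\ref{lem:pointwise} gives $\Psi\leq C$ near $o$, so $\norm{g_1}^2\geq I-C$ by Lemma~\ref{lem:projection}.

Since $\Theta$ is equivalent to $\omega_0$, the $\bar\partial$-Laplacian on $(n,1)$-forms is invertible. Hence $g_1=\bar\partial^*\eta$ for an $(n,1)$-form $\eta$ with $\bar\partial\eta=0$. Let $\xi$ be obtained from $\eta$ by raising the antiholomorphic index with $\omega_0$. The Bochner-Kodaira identity and $\bar\partial g_1=\bar\partial\Psi\wedge g$ give respectively
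\[
\norm{g_1}^2=\int_M\bigl(\abs{\xi}_\Theta^2+\abs{\bar\partial\xi}^2\bigr)e^{-\Psi}dV\;,\qquad
\norm{g_1}^2=\int_M\langle\xi^0,\xi\rangle_\Theta\,e^{-\Psi}dV\;.
\]
Expanding the square, we get
\[
E=\int_M\norm{\partial\Psi}_\Theta^2\,Ge^{b\varphi}dV-\norm{g_1}^2\;.
\]
Since $\Theta=b\omega+dd^ch$, the Cauchy-Schwarz inequality and \eqref{eqn:h} give $\norm{\partial\Psi}_\Theta^2\leq bN+C\varepsilon$. By Lemma~\ref{lem:integrals} and $S\to\infty$,
\[
0\leq E\leq\frac{bn}{t}J+C\varepsilon I-I+C=\Bigl(\frac{n(1-t)}t-1\Bigr)I+o(S)\;.
\]
As $I$ is comparable to $S$, this excludes $t_0>n/(n+1)$. For $t_0=n/(n+1)$ it gives $E=o(S)$.
\end{proof}

This proves Theorem~\ref{thm:Bergman}~(1). The hypothesis on $F$ in (2) says that $t_0=n/(n+1)$, so the sequence just constructed is available in that case.

\section{Convergence of rescaled potentials}\label{sec:convergence}

In this section, we will rescale the potentials $\varphi_j$ by elements of $\Gamma$, as in \cite{Lee,CL}. The defect \eqref{eqn:defect} is small only on average, so we choose these elements at random. The limit is a measure of Patterson type, similar to the one used by Ledrappier-Wang~\cite{LW}. From now on
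\[
t=\frac n{n+1}\;,\qquad b=\frac1{n+1}\;.
\]

For $\gamma\in\Gamma$, put $r=\rho_j(\gamma o)$ and
\[
\sigma_j^\gamma=\bigl(\rho_j\circ\gamma-r,\;e^rG_j\circ\gamma,\;e^{r-\varphi_j\circ\gamma},\;d(\gamma\,\cdot\,,o)-d(\gamma o,o)\bigr)\;.
\]
We give the third entry the weak-$*$ topology of $L^\infty$ on compact sets, and the others the topology of locally uniform convergence. By \eqref{eqn:rho}, Lemma~\ref{lem:pointwise} and the Cauchy estimates, the set of all $\sigma_j^\gamma$ has compact metrizable closure. The group acts continuously on this closure: for $\sigma=(\rho,G,Y,\beta)$,
\[
\sigma^\gamma=\bigl(\rho\circ\gamma-\rho(\gamma o),\;e^{\rho(\gamma o)}G\circ\gamma,\;e^{\rho(\gamma o)}Y\circ\gamma,\;\beta\circ\gamma-\beta(\gamma o)\bigr)\;.
\]

Let $P_j$ be the probability measure giving $\sigma_j^\gamma$ a mass proportional to $e^{-t_j\rho_j(\gamma o)}$. The normalizing sum is comparable to $S_j$ by \eqref{eqn:rho}. So for every positive measure $\nu$ on $M$ and every compact set $K$,
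\begin{equation}\label{eqn:average}
\int e^{t_j\rho_j(\gamma o)}\nu(\gamma K)\,dP_j\leq C_K\,\nu(M)/S_j\;.
\end{equation}
After passing to a subsequence, $P_j$ converges weakly to a probability measure $P$. Reindexing the sum which defines $P_j$ and taking the limit, we get
\begin{equation}\label{eqn:conformal}
\int f(\sigma^\gamma)e^{-t\rho(\gamma o)}dP(\sigma)=\int f(\sigma)\,dP(\sigma)\qquad(\gamma\in\Gamma)\;.
\end{equation}
Let $\cF$ be a bounded fundamental domain. The mean of $\int_\cF G^{t_j}dV$ for $P_j$ is at least $c$. Therefore the invariant set $\cX=\{\sigma:G\not\equiv0\}$ has $P(\cX)>0$.

\begin{theorem}\label{thm:limit}
For almost every $\sigma=(\rho,G,Y,\beta)\in\cX$, the following hold.
\begin{enumerate}
\item $G=\abs{F_\sigma}^2$ for a holomorphic $n$-form $F_\sigma$. We denote its zero set by $Z$.
\item $Y=e^{-\varphi}$, where $\varphi$ is plurisubharmonic, $C^1$ on $M$ and smooth on $M\setminus Z$. The form $\omega=dd^c\varphi$ is locally bounded on $M$, and $\omega^n=e^\varphi G\,dV$.
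\item $\rho$ is smooth, $dd^c\rho\geq c\omega_0$ and $\varphi\geq\rho-C$.
\item The vector field $V=e^{b\varphi}\grad_\omega\varphi$ is holomorphic on $M\setminus Z$.
\item $\beta$ is a horofunction of $M$.
\end{enumerate}
Moreover, with $N=\norm{\partial\varphi}_\omega^2$,
\begin{equation}\label{eqn:finite}
\int_\cX\int_\cF e^{-t\varphi}\bigl(\omega_0^n+\omega^n+N\omega^n+\omega_0\wedge\omega^{n-1}\bigr)\,dP<\infty\;.
\end{equation}
\end{theorem}

\begin{proof}
By Skorokhod's representation theorem, there are random elements $\gamma_j$ such that $\sigma_j^{\gamma_j}$ has law $P_j$ and converges almost surely to some $\sigma$ with law $P$. We work on the event $\sigma\in\cX$. Write $r_j=\rho_j(\gamma_jo)$ and
\[
\tilde\varphi_j=\varphi_j\circ\gamma_j-r_j\;,\quad\tilde h_j=h_j\circ\gamma_j-h_j(\gamma_jo)\;,\quad F_j=e^{(r_j+h_j(\gamma_jo))/2}\gamma_j^*F\;.
\]
By \eqref{eqn:h}, $\tilde h_j\to0$ in $C^\infty_{loc}$. Hence $\abs{F_j}^2\to G$, and Montel's theorem gives (1).

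Equation \eqref{eqn:KE} and Lemma~\ref{lem:pointwise} are unchanged by the rescaling. So the functions $\tilde\varphi_j$ are locally uniformly bounded below on $M$, and above on $M\setminus Z$. The maximum principle on small discs with boundary outside $Z$ bounds them above near $Z$ as well. By Lemma~\ref{lem:pointwise} again, $dd^c\tilde\varphi_j$ is locally uniformly bounded. Thus $\tilde\varphi_j\to\varphi=-\log Y$ in $C^1_{loc}$. On compact subsets of $M\setminus Z$ the right-hand side of \eqref{eqn:KE} is uniformly positive and Lipschitz. The interior $C^{2,\alpha}$ estimate for solutions with bounded Laplacian~\cite{Wang} and the Schauder estimates give smooth convergence there. This proves (2) and (3). Inequality \eqref{eqn:finite} follows from \eqref{eqn:average}, Lemma~\ref{lem:integrals} and Fatou's lemma.

Put $\tilde\Psi_j=b_j\tilde\varphi_j+\tilde h_j$. Pull back $\xi_j$ and $\xi_j^0$ by $\gamma_j$, and multiply both by the constant which turns the latter into $F_je^{\tilde\Psi_j}\otimes\grad_{dd^c\tilde\Psi_j}\tilde\Psi_j$. With the weight $e^{-\tilde\Psi_j}$, the integrand of \eqref{eqn:defect} is then multiplied by $e^{t_jr_j}$. By \eqref{eqn:average}, its integral over each compact set tends to $0$ in mean, hence almost surely along a subsequence. On $M\setminus Z$ we have $dd^c\tilde\Psi_j\to b\omega>0$. So, along a further subsequence, the rescaled $\xi_j$ converge to $F_\sigma\otimes V$ in $L^2_{loc}(M\setminus Z)$ while $\bar\partial\xi_j\to0$. This proves (4).

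For (5) it suffices that $\gamma_j\to\infty$ in probability on our event. Fix $\gamma$, a compact set $K$ and $\delta>0$. The functions $G_j\leq\abs{F}^2e^{\varphi_0}$ are uniformly bounded on $\gamma K$. So if $e^{\rho_j(\gamma o)}\max_{\gamma K}G_j>\delta$, then $e^{-\rho_j(\gamma o)}$ is bounded independently of $j$, and the probability that $\gamma_j=\gamma$ is $O(1/S_j)$. Since $S_j\to\infty$ and $G\not\equiv0$, the claim follows.
\end{proof}

We discard an invariant null set from $\cX$. Suppose that $\nu_\sigma$ are measures on $M$ with $\nu_{\sigma^\gamma}=\gamma^*\nu_\sigma$. Then \eqref{eqn:conformal} says that
\begin{equation}\label{eqn:invariant}
e^{-t\varphi(x)}\,d\nu_\sigma(x)\,dP(\sigma)\quad\text{is invariant under }(x,\sigma)\mapsto(\gamma^{-1}x,\sigma^\gamma)\;.
\end{equation}
In particular $e^{-t\varphi}\omega^n\,dP$ descends to a finite, nonzero measure $\mu$ on $\cY=(M\times\cX)/\Gamma$.

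\section{Existence of a proper holomorphic map to the ball}\label{sec:existence}

In this section, we will prove Theorem~\ref{thm:Bergman}~(2). The metric $\omega$ of Theorem~\ref{thm:limit} is K\"ahler-Einstein with $\Ric_\omega=-\omega$ on $M\setminus Z$. It is not known to be complete or $\Gamma$-invariant, so the theorems of \cite{CL,CLS} do not apply, and we use the finite measure $\mu$ instead. All assertions concern almost every $\sigma$.

\begin{lemma}\label{lem:constant}
We have $N\equiv n+1$ on $M\setminus Z$.
\end{lemma}

\begin{proof}
In terms of covariant derivatives for $\omega$, the holomorphicity of $V$ means $\varphi_{\alpha;\lambda}=-b\varphi_\alpha\varphi_\lambda$. Therefore
\[
N_\lambda=\varphi_{\alpha;\lambda}\varphi^\alpha+\varphi_\lambda=(1-bN)\varphi_\lambda\;,
\]
so $(1-bN)e^{b\varphi}$ is constant on the connected set $M\setminus Z$. Its sign is a $\Gamma$-invariant function of $\sigma$.

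Let $\Lambda=e^{-t\varphi}d^c\varphi\wedge\omega^{n-1}$. Since $\varphi$ is $C^1$ and $\omega$ is locally bounded, mollification shows that
\begin{equation}\label{eqn:Lambda}
d\Lambda=(1-bN)e^{-t\varphi}\omega^n
\end{equation}
as currents on all of $M$. The Cauchy-Schwarz inequality gives
\begin{equation}\label{eqn:speed}
\abs{\Lambda}\,dV\leq Ce^{-t\varphi}(N\omega^n+\omega_0\wedge\omega^{n-1})\;,
\end{equation}
so both $\Lambda$ and $d\Lambda$ are integrable over $\cY$. Take $\chi\in C_c^\infty(M)$ with $\sum_\gamma\chi\circ\gamma=1$. For every invariant set $A\subset\cX$, \eqref{eqn:invariant} gives
\[
\int_A\int_\cF d\Lambda\,dP=\int_A\int_M\chi\,d\Lambda\,dP=-\int_A\int_\cF\sum_\gamma d(\chi\circ\gamma)\wedge\Lambda\,dP=0\;.
\]
So the sets on which the sign is positive or negative are null.
\end{proof}

After normalizing the Ricci curvature to $-(n+1)$, this is the constant length in \cite{CL}, and $V$ is a constant multiple of the vector field found there. Let
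\[
W=\frac1{2(n+1)}\bigl(\grad_\omega\varphi+\overline{\grad_\omega\varphi}\bigr)\;,\qquad\text{so that }W\varphi=1\;.
\]

\begin{lemma}\label{lem:flow}
Almost every integral curve of $W$ is defined in $M\setminus Z$ for all time. The resulting flow $x\mapsto x_s$ on $\cY$ preserves $\mu$, and $\abs{W}\in L^1(\mu)$.
\end{lemma}

\begin{proof}
The contraction of $e^{-t\varphi}\omega^n$ with $W$ is a constant multiple of $\Lambda$, which is closed by \eqref{eqn:Lambda}. So the local flow preserves $\mu$, and $\abs{W}\in L^1(\mu)$ by \eqref{eqn:speed}. By Fubini's theorem, almost every integral curve has finite length on each bounded interval on which it is defined. Hence it stays in a compact subset of $M$ on that interval.

For fixed $\sigma$, the function $W\log G$ is locally integrable on $M$ for $e^{-t\varphi}\omega^n$, since $\Lambda$ is locally bounded and $d\log G\in L^1_{loc}$. The same argument shows that $\log G$ has finite variation along almost every such segment. So the segment stays away from $Z$, and the curve continues.
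\end{proof}

\begin{lemma}\label{lem:flat}
Near each point of $M\setminus Z$ there are holomorphic coordinates $(w,z)\in\CC\times\CC^{n-1}$ in which
\begin{equation}\label{eqn:Siegel}
\varphi=-(n+1)\log\bigl(\RE w-\abs{z}^2\bigr)\;.
\end{equation}
\end{lemma}

\begin{proof}
The function $y=e^{-b\varphi}$ satisfies $Vy=-bN=-1$. In coordinates with $V=-2\,\partial/\partial w$ we therefore have $y=\RE w-u(z)$. The form $\theta=dd^cu$ is a K\"ahler metric in the variables $z$, and $z$ is constant along the flow of $W$.

Let $\mathcal R$ be the $\omega$-norm of the difference between the curvature of $\omega$ and the tensor of constant holomorphic sectional curvature with Ricci curvature $-1$. At a given point take normal coordinates for $\theta$ and subtract a holomorphic function of $z$ from $w$. Then $u=\abs{z}^2+u_4+O(\abs{z}^5)$, where $u_4$ has bidegree $(2,2)$. The difference between $\varphi$ and the ball potential \eqref{eqn:Siegel} vanishes to fourth order at the point, with leading term $(n+1)u_4/y$. Since $\omega=(n+1)\theta/y$ in the $z$-directions there,
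\[
\mathcal R=\frac y{n+1}\,\norm{R_\theta}_\theta\;,
\]
where $R_\theta$ is the curvature of $\theta$. Thus $\mathcal R(x_s)=e^{-bs}\mathcal R(x)$. As $\mathcal R$ is a function on $\cY$, the Poincar\'e recurrence theorem gives $\mathcal R=0$. So $\theta$ is flat, and we can arrange $u=\abs{z}^2$.
\end{proof}

Let $\omega_\UB$ be the complete K\"ahler-Einstein metric of $\UB^n$ with Ricci curvature $-1$, and let $d_\UB$ be its distance.

\begin{proposition}\label{prop:developing}
There is a holomorphic map $\Phi:M\to\UB^n$ with $\omega=\Phi^*\omega_\UB$. It is unique up to $\Aut(\UB^n)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:flat} there is a multivalued developing map $\Phi$ on $M\setminus Z$, unique up to $\Aut(\UB^n)$. Since $M$ is simply connected, $\pi_1(M\setminus Z)$ is normally generated by small loops around regular points of $Z$. If these have trivial monodromy, then $\Phi$ is single valued and extends to $M$ by the Riemann extension theorem and the maximum principle. So suppose that the monodromy $A$ around an irreducible component $Z_1$ is nontrivial.

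We first show that $dd^c(\varphi|_{Z_1})$ is degenerate at each point of $Z_1$ which is regular in $Z$. Near such a point $\omega$ is bounded. Hence $\Phi$ is Lipschitz on a sector around $Z_1$, and shrinking loops around $Z_1$ have $\omega$-length tending to $0$. So $\Phi$ has a holomorphic limit $p$ on $Z_1$, with values in the fixed point set of $A$ in $\UB^n$. We may thus assume that $A$ is unitary. The equation $\omega^n=e^\varphi G\,dV$ shows that the Jacobian of $\Phi$, divided by $F_\sigma$, has modulus between two positive constants. Its log-modulus extends pluriharmonically across $Z_1$, so the Jacobian is single valued and $\det A=1$. As $A$ is not the identity, its fixed point set has dimension at most $n-2$. So $p$ has rank at most $n-2$. The continuous function $\varphi+(n+1)\log(1-\abs{\Phi}^2)$ is pluriharmonic outside $Z_1$, hence also across it. Therefore $\varphi|_{Z_1}$ is smooth near our point, and $dd^c(\varphi|_{Z_1})=p^*\omega_\UB$ is degenerate.

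On the other hand, choose $\varepsilon>0$ with $dd^c(\rho-\varepsilon\varphi_0)>0$. By Theorem~\ref{thm:limit}~(3), the function $u=\rho-\varepsilon\varphi_0-\varphi$ tends to $-\infty$ at infinity. Since $M$ is Stein, there is a holomorphic function $f$ vanishing on the singular set of $Z$ but not at some point $x\in Z_1$. Take a relatively compact open set $U\subset Z_1$ containing $x$ with $\sup_{\partial U}u<u(x)$. For small $\delta>0$, the function $u+\delta\log\abs{f}$ attains its maximum over $\overline U$ at an interior point where $f\neq0$. At that point $dd^c(\varphi|_{Z_1})\geq dd^c(\rho-\varepsilon\varphi_0)|_{Z_1}>0$, a contradiction.
\end{proof}

Identify $\UB^n$ with the Siegel domain $\{\RE w>\abs{z}^2\}$. By analytic continuation, we may choose $\Phi=(w,z)$ so that \eqref{eqn:Siegel} holds on all of $M$. Hence $\varphi$ is constant on the fibers of $\Phi$, and the flow of $W$ covers a flow on the ball. The Schwarz lemma on coordinate balls of fixed size shows that $\Phi$ and $\varphi$ are Lipschitz for $\omega_0$.

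The next step is the only place in this section where $\Gamma$ has to be word hyperbolic.

\begin{proposition}\label{prop:proper}
The map $\Phi$ is proper.
\end{proposition}

\begin{proof}
\emph{Step 1: almost all orbits have a common endpoint.} By Lemma~\ref{lem:flow} and Kingman's theorem, for almost every $x$ the ratio $d(x,x_s)/\abs{s}$ has the same finite limit $\ell$ as $s\to\pm\infty$. Moreover the length of the orbit over $[s,s+1]$ is $o(\abs{s})$. We have $\ell>0$, since $\varphi$ is Lipschitz and $\varphi(x_s)=\varphi(x)+s$. In a Gromov hyperbolic space, these properties imply that each half of the orbit stays within distance $o(\abs{s})$ of a geodesic ray traversed at speed $\ell$ (\cite[Theorem 7.2]{Kai}).

The horofunction $\beta$ differs by a bounded amount from a Busemann function of a point $\zeta\in\partial\Gamma$, which depends only on $\sigma$. So $\beta(x_s)/\abs{s}$ tends to $-\ell$ along a half orbit ending at $\zeta$, and to $\ell$ along any other. By Birkhoff's theorem, $\beta(x_s)/s$ has the same limit in both directions. Hence exactly one of the two endpoints is $\zeta$.

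Let $L(x)$ be the union of the geodesics joining the two endpoints. Since $\varphi$ is Lipschitz, it tends to $\pm\infty$ at the two ends of $L(x)$. So $\varphi$ is proper on each closed neighborhood of $L(x)$ of bounded width. By hyperbolicity there is a constant $\delta$ such that any two geodesics ending at $\zeta$ are eventually $\delta$-close.

\smallskip

\emph{Step 2: finiteness of fibers.} For integers $r,k\geq1$, let $A_r=\{x:d(x,L(x))\leq r\}$, and let $B_{r,k}$ be the set of $x$ for which
\begin{equation}\label{eqn:sheets}
\{x'\in M\setminus Z:\Phi(x')=\Phi(x),\ d(x',L(x))\leq r+\delta\}
\end{equation}
has at most $k$ elements. The set \eqref{eqn:sheets} is bounded by Step 1 and consists of isolated points of an analytic set, so it is finite. Thus $A_r$ increases to almost all of $\cY$, and so does $B_{r,k}$ as $k\to\infty$. By Birkhoff's theorem, almost every orbit visits each of these sets with a frequency which is the same in both time directions. These frequencies tend to $1$ as $r\to\infty$ and as $k\to\infty$ respectively. Let $\cY_r$ be the set of points whose orbits have all the properties above and visit $A_r$ with frequency greater than $3/4$. The sets $\cY_r$ increase to a set of full measure.

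We claim that, for fixed $\sigma$, each fiber of $\Phi$ has finitely many points in $\cY_r$. If not, infinitely many of them tend to $\zeta$ in the same time direction, say as $s\to+\infty$. Fix one of them, $x$, and choose $k$ so that its orbit visits $B_{r,k}$ with frequency greater than $3/4$. For any other one $x'$, the times at which $x_s\in B_{r,k}$ and $x'_s\in A_r$ have lower density greater than $1/2$. At all large such times, $x'_s$ belongs to the set \eqref{eqn:sheets} of $x_s$. Distinct points remain distinct under the flow. Taking $2k$ points $x'$, we find a time at which $x_s\in B_{r,k}$ and yet its set \eqref{eqn:sheets} has more than $k$ elements. This proves the claim.

\smallskip

\emph{Step 3: mass transport.} For $x'\in\cY_r$, let $k_r(x')$ be the number of points of $\cY_r$ in its fiber. Consider the measure
\[
e^{-t\varphi(x)}dV(x)\;\frac{\omega^n(x')}{k_r(x')}\;dP(\sigma)\quad\text{on}\quad\{x'\in\cY_r,\ d_\UB(\Phi(x),\Phi(x'))<2\}\;.
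\]
By \eqref{eqn:conformal} it is invariant under the diagonal action of $\Gamma$ on $M\times M\times\cX$. So it gives the same mass to the two fundamental domains $\{x\in\cF\}$ and $\{x'\in\cF\}$. By the area formula, the integral in $x'$ is at most the volume of a ball of radius $2$ in $\UB^n$. Thus the first mass is finite by \eqref{eqn:finite}, and hence so is the second.

Since $r$ is arbitrary and $\varphi$ is bounded over bounded subsets of the ball, we conclude that for almost every $x'$ the preimage of the ball of radius $2$ about $\Phi(x')$ has finite volume. As $\Phi$ is Lipschitz and $M$ has bounded geometry, the preimage of the ball of radius $1$ is bounded. These unit balls cover the closure of $\Phi(M)$ in $\UB^n$, so $\Phi$ is proper.
\end{proof}

Now fix one $\sigma$ for which $\Phi$ is proper. Its equivariance follows from the rigidity of proper holomorphic correspondences of the ball. We include the argument, which goes back to Bedford-Bell~\cite{BB}.

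\begin{lemma}\label{lem:correspondence}
If $\Phi_1,\Phi_2:M\to\UB^n$ are proper holomorphic maps, then $\Phi_2=A\circ\Phi_1$ for some $A\in\Aut(\UB^n)$.
\end{lemma}

\begin{proof}
Both maps are finite branched coverings, as $M$ is Stein. The operator $T=\Phi_{1*}\Phi_2^*$ is bounded on $L^2$ forms of type $(n,0)$ and preserves compactness of supports. Both $T$ and its adjoint $\Phi_{2*}\Phi_1^*$ preserve holomorphic forms, so $T$ commutes with the Bergman projection of the ball. Every polynomial $n$-form is the projection of a form supported in $\{\abs{z}\leq1/2\}$. By the explicit Bergman kernel, $T$ therefore maps polynomial forms to forms holomorphic on a fixed larger ball.

Near a generic point let $f_1,\dots,f_k$ be the distinct branches of $\Phi_2\circ\Phi_1^{-1}$, with multiplicities $m_i$ and Jacobians $J_i$. Let $l$ be a linear function separating the branches. We have shown that the sums $s_\nu=\sum_im_iJ_i\,l(f_i)^\nu$, $\nu\geq0$, extend to the larger ball. They satisfy a linear recurrence whose coefficients are, up to sign, the elementary symmetric functions of the $l(f_i)$. Moreover
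\[
\det(s_{\nu+\nu'})_{0\leq\nu,\nu'<k}=\prod_im_iJ_i\prod_{i<i'}\bigl(l(f_i)-l(f_{i'})\bigr)^2\not\equiv0\;.
\]
So these symmetric functions extend meromorphically. Use $n$ independent functions $l$, and take a point of the unit sphere outside the polar and discriminant sets. Near this point a branch extends holomorphically. It is nonconstant and, by properness, maps the sphere into the sphere. For $n\geq2$ such a germ is an automorphism $A$ of the ball, by Alexander's theorem~\cite{Alex}. Thus $\Phi_2=A\circ\Phi_1$ on an open set, hence on $M$.
\end{proof}

Applying the lemma to $\Phi$ and $\Phi\circ\gamma$ for $\gamma\in\Gamma$ completes the proof of Theorem~\ref{thm:Bergman}.

\begin{remark}
The divisor $Z$ can really occur. Let $X$ be a cyclic covering of a compact ball quotient, branched along a smooth ample divisor. It has the same fundamental group, and $M$ is a finite branched covering of $\UB^n$. At an unramified point $o$, the trace of $F$ is a nonzero multiple of a Bergman form of the ball. So the hypothesis of Theorem~\ref{thm:Bergman}~(2) holds. The same example shows that asphericity cannot be dropped from Theorem~\ref{thm:main}.
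\end{remark}

\section{Conformal dimension of the boundary at infinity}

In this section, we will bound the integrability of $F$ in terms of $\Cdim(\partial\Gamma)$. Let $X$ be as in Theorem~\ref{thm:main}. A compact aspherical K\"ahler manifold with word hyperbolic fundamental group is K\"ahler hyperbolic (\cite{Gromov}, see also \cite{ChY}), so Theorem~\ref{thm:Bergman} applies.

We recall two facts for $1<q<\infty$. The $L^q$ de Rham cohomology of $M$ is the simplicial $\ell^q$ cohomology of an invariant triangulation~\cite{GKS}. A quasi-isometry between uniformly contractible complexes of bounded geometry induces an isomorphism in $\ell^q$ cohomology~\cite{BP}. The relation between higher $\ell^q$ cohomology and the conformal dimension was studied by Bourdon~\cite{Bou16}. We give a direct proof of the statement we need.

\begin{lemma}\label{lem:vanishing}
If $q>1$ and $(n-1)q>\Cdim(\partial\Gamma)$, then every closed $L^q$ form of degree $n$ on $M$ is the differential of an $L^q$ form.
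\end{lemma}

\begin{proof}
Choose an Ahlfors $Q$-regular metric of diameter less than $1$ in the quasisymmetry class of $\partial\Gamma$, with $Q<(n-1)q$. Let $V_l$ be a maximal $2^{-l}$-separated subset, for $l\geq0$. Join $\zeta\in V_l$ to $\zeta'\in V_{l'}$ if $\abs{l-l'}\leq1$ and the balls $B(\zeta,2^{1-l})$ and $B(\zeta',2^{1-l'})$ meet. This graph on the disjoint union of the $V_l$ has bounded valence and is quasi-isometric to $\Gamma$ (\cite{BP}). Its Rips complexes of large parameter are uniformly contractible, and so is $M$. Hence they all compute the $L^q$ cohomology of $M$, compatibly with restriction. It therefore suffices to find, for each $R$, some $R'$ such that every alternating $\ell^q$ cocycle $u$ of degree $n$ at scale $R'$ becomes the coboundary of an $\ell^q$ cochain at scale $R$.

Let $(\theta_v)_{v\in V_j}$ be a $C2^j$-Lipschitz partition of unity subordinate to the balls $B(v,2^{1-j})$. For a vertex $x=\zeta\in V_l$, define a convex combination of vertices by
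\[
\pi_jx=\sum_{v\in V_j}\theta_v(\zeta)\,v\quad(j<l)\;,\qquad\pi_jx=x\quad(j\geq l)\;.
\]
The map $\pi_0$ is constant. Extend $u$ multilinearly, order the vertices, and put
\[
Ku(x_0,\dots,x_{n-1})=\sum_{j\geq0}\sum_{i=0}^{n-1}(-1)^iu(\pi_jx_0,\dots,\pi_jx_i,\pi_{j+1}x_i,\dots,\pi_{j+1}x_{n-1})
\]
for ordered simplices of diameter at most $R$. If $x_0\in V_l$, the terms with $j\geq l+R$ vanish. All vertices in the $j$-th term lie within a distance $C_R$ of a chosen vertex $v_j(x_0)$ in the support of $\pi_jx_0$. So $Ku$ is defined for $R'$ large, and the prism identity shows that its coboundary is $u$.

For $j\leq l+R$ we have $\norm{\pi_jx_i-\pi_jx_0}_{\ell^1}\leq C_R2^{j-l}$. In each term of $Ku$, subtract $\pi_jx_0$ from the next $i$ entries, and $\pi_{j+1}x_i$ from the last $n-1-i$ entries. This does not change the value of the alternating form $u$, and produces $n-1$ differences. Therefore
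\[
\abs{Ku(x_0,\dots,x_{n-1})}\leq C_R\sum_{j\leq l+R}2^{(n-1)(j-l)}\,\hat u(v_j(x_0))\;,
\]
where $\hat u(v)$ is the maximum of $\abs{u}$ within distance $C_R$ of $v$, so that $\hat u\in\ell^q$. For fixed $s=l-j$, Ahlfors regularity shows that $x_0\mapsto v_{l-s}(x_0)$ is at most $C_R2^{Qs}$-to-one. By Minkowski's inequality,
\[
\norm{Ku}_{\ell^q}\leq C_R\sum_{s\geq-R}2^{(Q/q-(n-1))s}\,\norm{\hat u}_{\ell^q}<\infty\;.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:dimension}
If $M$ carries a nonzero holomorphic $n$-form $F\in L^p(dV)$ with $1<p\leq2$, then
\[
\Cdim(\partial\Gamma)\geq\frac{(n-1)p}{p-1}\;.
\]
\end{proposition}

\begin{proof}
Suppose not, and let $q=p/(p-1)\geq p$. The form $F$ is bounded by the mean value inequality, so it lies in $L^q$. By Lemma~\ref{lem:vanishing}, $\overline F=d\alpha$ with $\alpha\in L^q$. Then $F\wedge\alpha$ and its differential $\pm F\wedge\overline F$ are integrable. Stokes' theorem on the complete manifold $M$ gives $\int_MF\wedge\overline F=0$, a contradiction.
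\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $o$ so that the Bergman form $F$ is nonzero. By Theorem~\ref{thm:Bergman}~(1), we may let $p$ decrease to $2n/(n+1)$ in Proposition~\ref{prop:dimension}. This gives $\Cdim(\partial\Gamma)\geq2n$. For a ball quotient equality holds, since the Carnot-Carath\'eodory metric of the sphere is Ahlfors $2n$-regular.

Conversely, suppose that $\Cdim(\partial\Gamma)=2n$. By Proposition~\ref{prop:dimension}, $F\notin L^p$ for every $p<2n/(n+1)$. So Theorem~\ref{thm:Bergman}~(2) gives an equivariant finite branched covering $\Phi:M\to\UB^n$. The action of $\Gamma$ on $\UB^n$ is then properly discontinuous and cocompact. It is free, because the fundamental group of a closed aspherical manifold has no torsion. The induced finite holomorphic map $X\to\UB^n/\Gamma$ is an isomorphism on fundamental groups between aspherical manifolds, hence a homotopy equivalence. So it has degree one, and it is a biholomorphism.
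\end{proof}

\begin{remark}
Suppose that the group $\Gamma$ of Theorem~\ref{thm:main} acts properly and cocompactly by isometries on a proper $\mathrm{CAT}(-1)$ space. The visual metric of that space is Ahlfors regular, with dimension the critical exponent of the action~\cite{Coo}. So this exponent is at least $2n$, and it exceeds $2n$ by an amount independent of the action unless $X$ is a ball quotient. In particular this applies to the volume entropy of any Riemannian metric on $X$ with sectional curvature at most $-1$, whether or not that metric is K\"ahler.
\end{remark}

\end{document}
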